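\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[linesnumbered,noend,ruled,vlined]{algorithm2e}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\tO}{\tilde{O}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\load}{load}
\DeclareMathOperator{\Bout}{Out}
\DeclareMathOperator{\Bin}{In}

\title{Weighted Matroid Intersection\\ with $\tO(n\sqrt{r}\log W)$ Independence Queries}
\author{Claude}
\date{Autonomous unpublished manuscript}

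\begin{document}
\maketitle

\begin{abstract}
We study the number of independence oracle queries needed to find a maximum weight common independent set of two matroids. We give a randomized algorithm that always returns an optimal solution and makes $\tO(n\sqrt r\log W)$ queries in expectation. Here $n$ is the size of the ground set, $r$ is the largest size of a common independent set, and $W$ bounds the integer weights. The previous bounds were $\tO(nr\log W)$ by Ene-Nguyen [2026] and, without weights, $\tO(nr^{3/4})$ by Blikstad [ICALP 2021]. Our result also improves the $\tO(nr^{3/4}\log W)$ bound of Tu [ISAAC 2022], which uses the stronger rank oracle.

The algorithm solves a continuous relaxation, rounds it, and finishes with shortest augmenting paths. For the relaxation, we move the dual solution by a bijective momentum rule and add a little noise. An entropy argument shows that few elements are then close to entering a greedy basis, so that a step needs far fewer than $n$ queries on average. We also show that a shortest augmenting path can be found with $\tO(n)$ queries, and that $\tO(n/\varepsilon)$ queries give a $(1-\varepsilon)$-approximation for the unweighted problem.
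\end{abstract}

\section{Introduction}

\subsection{Matroid Intersection}

An independence oracle is a one-sided tool. Given a basis and an element outside it, binary search finds an element to remove with $O(\log n)$ queries~\cite{CLSSW,Ngu}. Given an element to remove, finding a replacement can take a linear number of queries. A rank oracle handles both tasks quickly, and many matroid algorithms are accordingly faster with a rank oracle.

Monotone submodular maximization is one example. For every fixed $\varepsilon>0$, Kobayashi-Terao~\cite{KT} obtained a $(1-1/e-\varepsilon)$-approximation over a matroid of rank $r$ with $\tO(n\sqrt r)$ value and independence queries, or with $\tO(n+r^{3/2})$ value and rank queries.\footnote{Throughout, $\tO$ suppresses factors polylogarithmic in $n$.} After an improvement by Buchbinder-Feldman~\cite{BF}, Terao~\cite{Ter1} removed the difference between the two oracles by giving a nearly linear algorithm.

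A polynomial difference has remained for the basic exact problem of the area. In \emph{weighted matroid intersection}, we are given matroids $\M_1=(V,\I_1)$ and $\M_2=(V,\I_2)$ on $n$ elements and weights $c\in\Z^V$, and we look for $S\in\I_1\cap\I_2$ maximizing $c(S)$. Let $W\ge2$ bound $\|c\|_\infty$, and let $r\ge1$ be the largest size of a common independent set.

For the unweighted problem, Cunningham~\cite{Cun} used $O(nr^{3/2})$ independence queries. Nguyen~\cite{Ngu} and Chakrabarty-Lee-Sidford-Singla-Wong~\cite{CLSSW} reduced this to $\tO(nr)$, and the latter paper showed that $\tO(n\sqrt r)$ rank queries suffice. Blikstad-van den Brand-Mukhopadhyay-Nanongkai~\cite{BBMN} gave the first subquadratic algorithm with an independence oracle, based on finding one augmenting path with $\tO(n\sqrt r)$ queries. Blikstad~\cite{Bli} then reached $\tO(nr^{3/4})$.

For the weighted problem, the cutting plane method of Lee-Sidford-Wong~\cite{LSW} uses $\tO(n^2\log W)$ independence queries. Ene-Nguyen~\cite{EN} recently improved this to $\tO(nr\log W)$. Combining \cite{Bli} with the reduction of Huang-Kakimura-Kamiyama~\cite{HKK} gives the pseudopolynomial bound $\tO(nr^{3/4}W)$. With a rank oracle, Tu~\cite{Tu} obtained $\tO(nr^{3/4}\log W)$.

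\subsection{Our Results}

We show that the bound of \cite{CLSSW} for the unweighted problem with a rank oracle extends to the weighted problem with an independence oracle, at the cost of a factor $\tO(\log W)$.

\begin{theorem}\label{thm:main}
There is a randomized algorithm that always finds a maximum weight common independent set and makes $\tO(n\sqrt r\log W)$ independence oracle queries in expectation.
\end{theorem}

For $r=\Theta(n)$, the exponent of $n$ drops from $2$ to $3/2$ in the weighted case and from $7/4$ to $3/2$ in the unweighted case. The bound has the same form as the classical bound of Gabow-Tarjan~\cite{GT} for weighted bipartite matching.

The theorem also applies in the oracle model of \cite{KT}. Let $f(S)=\max\{c(I)\mid I\subseteq S,\ I\in\I_2\}$ be a weighted matroid rank function. After discarding the elements with $f(\{e\})=0$, we have $c(e)=f(\{e\})$, and $S\in\I_2$ if and only if $f(S)=c(S)$. Hence these submodular functions can be maximized \emph{exactly} over a matroid with $\tO(n\sqrt r\log W)$ value and independence queries.

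Theorem~\ref{thm:main} follows from two results. To state them, suppose that both matroids have rank $\rho$ and that they have a common basis. The \emph{excess} of a pair $w_1,w_2\in\Z^V$ is
\[
\max_{B\text{ basis of }\M_1}w_1(B)+\max_{B\text{ basis of }\M_2}w_2(B)-\max_{B\text{ common basis}}(w_1+w_2)(B)\ \ge 0 .
\]
The first result produces two maximum weight bases that almost coincide.

\begin{theorem}\label{thm:near}
Let $1\le k\le\rho$ and $K=2^{11\lceil\log_2n\rceil}$. Given a pair $w_1,w_2$ of excess at most $7\rho$, a randomized algorithm computes $\tilde w_1,\tilde w_2\in\Z^V$ and a $\tilde w_i$-maximum basis $B_i$ of $\M_i$ for $i=1,2$, with the following guarantees:
\begin{itemize}
\item $\|\tilde w_1+\tilde w_2-K(w_1+w_2)\|_\infty\le4n^4$, and the excess of $\tilde w_1,\tilde w_2$ is at most $n^{17}$;
\item $|B_1\setminus B_2|\le k$ with probability at least $1-1/n$;
\item the expected number of independence queries is $\tO(n\rho/k)$.
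\end{itemize}
\end{theorem}

The second result removes one unit of difference at nearly linear cost.

\begin{theorem}\label{thm:augment}
Suppose we are given a pair $w_1,w_2$ of excess at most $n^{17}$ and $w_i$-maximum bases $B_i$ of $\M_i$ with $B_1\ne B_2$. With $\tO(n)$ expected independence queries, we can compute a new pair and new maximum bases so that $w_1+w_2$ is unchanged, the excess does not increase, and $|B_1\setminus B_2|$ decreases by one.
\end{theorem}

The proof of Theorem~\ref{thm:near} also gives an approximation algorithm.

\begin{theorem}\label{thm:approx}
For $\varepsilon\in(0,1)$, a common independent set of size at least $(1-\varepsilon)r$ can be found with probability at least $1-1/n$ using $\tO(n/\varepsilon)$ expected independence queries.
\end{theorem}

The earlier bounds for this task are $\tO(n/\varepsilon+r/\varepsilon^5)$ by Blikstad-Tu~\cite{BT} and $O(n\varepsilon^{-2}\log r)$ by Huang-Kobayashi~\cite{HK}. The bound $\tO(n/\varepsilon)$ was known with a rank oracle~\cite{CLSSW}. The powers of $\log n$ in our results are large, and we have not tried to reduce them.

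\subsection{Overview of Our Algorithm}

\paragraph*{Continuous Relaxation.}
Following the weight splitting approach of Frank~\cite{Fra}, we write $c=w_1+w_2$ and keep a greedy basis $B_i$ for each $w_i$. Then $b=\one_{B_1}-\one_{B_2}$ is a subgradient of the dual objective. We want the time average of $b$ to have $\ell_1$-norm at most $k$. Our method takes $\tO(n\rho/k^2)$ steps, so we can afford only $\tO(k)$ queries per step.

The weights move at bounded speed, so an element whose weight is far from the value at which it enters a basis can be ignored for a long time. We therefore need a rule under which few elements are near their thresholds. We accumulate $-b$ in a momentum vector, move in the direction of its sign, and add one random bit to each coordinate. Apart from the noise, this step is a bijection, and so the entropy of the state never decreases. The entropy is always $O(n\log n)$, so a typical step adds very little of it. This forces the distribution of the state to be nearly invariant under shifting one weight, which makes it unlikely that a weight is near its threshold. The same estimate controls the error in the conservation of energy, and this keeps the momentum small.

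\paragraph*{Rounding.}
Swap rounding~\cite{CVZ,KT} rounds a point in one matroid polytope, whereas we need a set that is independent in two matroids. We solve the relaxation repeatedly with random weights, and each time we restrict both matroids to faces of their base polytopes. The faces are direct sums. After $O(\log n)$ rounds their summands intersect in the pattern of a forest, and a greedy algorithm is then optimal.

\paragraph*{Shortest Augmenting Paths.}
In an exchange graph we cannot cheaply scan the arcs at an arbitrary vertex, but we can relax all arcs inside a vertex set $Z$ with $\tO(|Z|)$ queries. We build a schedule of such relaxations, of total size $\tO(n)$, that approximates every path of length at most $R$ within a polylogarithmic factor. The approximation tells us when a vertex can next become relevant, which is enough to compute exact distances somewhat beyond $R$. Exact distances in turn give a schedule for $2R$.

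\subsection{Related Work}

Scaling algorithms for weighted matroid intersection go back to Fujishige-Zhang~\cite{FZ} and Shigeno-Iwata~\cite{SI}. Fast approximation algorithms for the weighted problem appear in \cite{HK,Qua,Ter2}.

Several of our tools adapt ideas from other areas. Hamiltonian dynamics have been used for smooth convex optimization~\cite{MPTOD,WSFMWW}, and Nishimura-Dunson-Lu~\cite{NDL} used the $\ell_1$-norm as kinetic energy for sampling. Our entropy estimate is a discrete analogue of de Bruijn's identity, in the spirit of the averaged Fisher information bounds of~\cite{BCESZ}. The girth doubling argument in our rounding is due to Fenner-Gurjar-Thierauf~\cite{FGT}, and Gurjar-Thierauf~\cite{GuT} extended it to matroid intersection.

Our shortest path algorithm uses directed low-diameter decompositions~\cite{BNW,ABC} and the random ordering argument of C\u{a}linescu-Karloff-Rabani~\cite{CKR}. Overlapping parts that capture all short paths appear in the work of Haeupler-Jiang-Saranurak~\cite{HJS} and Li~\cite{Li}. Hierarchies of decompositions were used to approximate distances by acyclic graphs in~\cite{AHW}. Our passage from approximate to exact distances resembles that of Cao-Fineman-Russell~\cite{CFR}.

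\subsection{Paper Organization}

Section~\ref{sec:prelim} collects standard facts, and Section~\ref{sec:main} derives Theorem~\ref{thm:main} from Theorems~\ref{thm:near} and~\ref{thm:augment}. Sections~\ref{sec:relax} and~\ref{sec:round} treat the relaxation and the rounding, and together prove Theorem~\ref{thm:near}. Theorems~\ref{thm:augment} and~\ref{thm:approx} are proved in Sections~\ref{sec:paths} and~\ref{sec:approx}.

\section{Preliminaries}\label{sec:prelim}

\paragraph*{Basic Notation.}
We write $w(S)=\sum_{e\in S}w(e)$, and $\one_S$ is the characteristic vector of $S$. The function $\sign$ acts coordinatewise, with $\sign(0)=0$. A query always means an independence query. We assume that $n$ exceeds a suitable absolute constant, since smaller instances can be solved by enumeration.

\paragraph*{Matroids and Faces.}
We refer to \cite[Chapters 39--41]{Sch} for the following facts. The \emph{base polytope} of a matroid is the convex hull of the characteristic vectors of its bases. The \emph{greedy basis} for a linear order of $V$ consists of the elements that are not spanned by their predecessors. A basis is the greedy basis if and only if every element outside it comes last in its fundamental circuit. A basis is $w$-maximum if and only if no single exchange increases its weight.

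Let $\cP=(V_1,\dots,V_l)$ be an ordered partition of $V$ into \emph{blocks}. We write $\M^\cP$ for the direct sum of the minors $(\M|V_{\le j})/V_{<j}$, where $V_{\le j}=V_1\cup\dots\cup V_j$ and $V_{<j}=V_{\le j}\setminus V_j$. Its bases are exactly the greedy bases of $\M$ for orders that list $V_1,\dots,V_l$ in turn. In particular, splitting blocks into consecutive smaller blocks can only shrink the family of bases. If $w$ is constant on blocks and strictly decreases from block to block, then the bases of $\M^\cP$ are the $w$-maximum bases of $\M$. Once a basis $B$ of $\M^\cP$ is known, one query tests a set $I\subseteq V_j$: it is independent in $\M^\cP$ if and only if $I\cup(B\cap V_{<j})$ is independent in $\M$.

\begin{lemma}\label{lem:edmonds}
Let $x_1,x_2$ lie in the base polytopes of two matroids of rank $\rho$ on $V$. Then there is a common independent set of size at least $\rho-\|x_1-x_2\|_1/2$.
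\end{lemma}

\begin{proof}
By Edmonds' theorem, the largest size equals $\mathrm{rank}_1(S)+\mathrm{rank}_2(V\setminus S)$ for some $S$. This is at least $x_1(S)+x_2(V\setminus S)\ge\sum_e\min\{x_1(e),x_2(e)\}=\rho-\|x_1-x_2\|_1/2$.
\end{proof}

\paragraph*{Binary Search Technique.}
We access fundamental circuits through the following lemma.

\begin{lemma}[\cite{CLSSW,Ngu}]\label{lem:binary}
Let $B$ be a basis, let $v\notin B$, and let $T\subseteq B$ be linearly ordered. With $O(\log n)$ queries, we can find the first $u\in T$ such that $B-u+v$ is a basis, or learn that there is none.
\end{lemma}

\paragraph*{Entropy.}
Let $H$ denote Shannon entropy with natural logarithms. For finitely supported distributions $\nu,\nu'$, let $h(\nu,\nu')=\|\sqrt\nu-\sqrt{\nu'}\|_2$. This is a metric, and it does not increase when the same random map is applied to both distributions. With $\bar\nu=(\nu+\nu')/2$, the standard inequality $\mathrm{KL}\ge h^2$ gives
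\begin{equation}\label{eq:js}
H(\bar\nu)-\frac{H(\nu)+H(\nu')}2=\frac{\mathrm{KL}(\nu\|\bar\nu)+\mathrm{KL}(\nu'\|\bar\nu)}2\ge\frac{h(\nu,\bar\nu)^2+h(\nu',\bar\nu)^2}2\ge\frac{h(\nu,\nu')^2}4 .
\end{equation}

\section{Weighted Matroid Intersection Algorithm (Proof of Theorem~\ref{thm:main})}\label{sec:main}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We first make the standard reduction to common bases. Delete the elements of negative weight and greedily find a maximal common independent set. If it is empty, we are done. Otherwise let $\rho$ be twice its size. Then $\rho\le2r$, and no common independent set has more than $\rho$ elements. Add $\rho$ free elements of weight zero to both matroids and truncate them to rank $\rho$. Every common independent set now extends to a common basis of the same weight. The ground set grows by a factor of at most three, and we keep calling its size $n$.

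We process the bits of the weights, starting with the most significant one. Let $c$ be the vector formed by the bits read so far. We maintain integer vectors with $w_1+w_2=c$ and excess at most $3\rho$, starting from $c=w_1=w_2=0$.

Let $z\in\{0,1\}^V$ be the next vector of bits. Replace $(c,w_1,w_2)$ by $(2c+z,2w_1,2w_2+z)$. The excess is now at most $7\rho$. Apply Theorem~\ref{thm:near} with $k=\sqrt\rho$, and then apply Theorem~\ref{thm:augment} until the two bases coincide. The expected number of augmentations is at most $k+\rho/n$, so we make $\tO(n\sqrt\rho)$ queries in expectation.

We obtain a common basis $B$ and vectors $\hat w_1,\hat w_2$ such that $B$ is $\hat w_i$-maximum in $\M_i$ for both $i$, and $\hat c=\hat w_1+\hat w_2$ satisfies $\|\hat c-Kc\|_\infty\le4n^4$. Thus $B$ maximizes $\hat c$ among common bases. Since $c$ is integral and $8\rho n^4<K$, it also maximizes $c$.

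Finally set $w_1=\lfloor\hat w_1/K\rfloor$ and $w_2=c-w_1$. Coordinatewise, $w_1\le\hat w_1/K$ and $w_2\le\hat w_2/K+2$. The two maximum basis weights therefore sum to at most $\hat c(B)/K+2\rho\le c(B)+3\rho$, which restores the invariant. After $O(\log W)$ bits, we return the original elements of $B$.
\end{proof}

\section{Algorithm for the Continuous Relaxation}\label{sec:relax}

In this section we fix matroids $\M_1,\M_2$ of rank $\rho$, ordered partitions $\cP_1,\cP_2$, and a number $k\in[1,\rho]$. We do not assume that a common basis exists. We use the parameters
\begin{gather*}
\lambda=\lceil\log_2n\rceil,\qquad J=11\lambda(\lambda+1),\qquad L=2J,\qquad s=L+1,\qquad Q=2s+1,\\
\kappa=\frac kJ,\qquad N=\left\lceil\frac{2^{27}L^4\rho\, n\ln n}{\kappa^2}\right\rceil,\qquad D=(Q+s)N,\qquad\Lambda=\sqrt{7\rho Nn\ln n}.
\end{gather*}
Those in the first line are polylogarithmic. There will be at most $J$ scales, each adding $\kappa$ to the error. A scale consists of runs of at most $N$ steps, and a weight moves by at most $D$ in a run. Since $1/J\le\kappa\le\rho$, we have
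\begin{equation}\label{eq:param}
D\le n^3,\qquad \rho\le\kappa N,\qquad 7n\ln n\le\Lambda\le\frac{\kappa N}{2^{12}L^2}=\tO(n\rho/k).
\end{equation}

For $c,y\in\Z^V$, put $w_1=y$ and $w_2=c-y$. Order $V$ first by the blocks of $\cP_i$, then by decreasing $w_i$, and then by a fixed order. Let $B_i$ be the greedy basis of $\M_i$ for this order. It is a $w_i$-maximum basis of $\M_i^{\cP_i}$. Define
\[
g(y)=w_1(B_1)+w_2(B_2),\qquad b(y)=\one_{B_1}-\one_{B_2}.
\]
Then $g(y')\ge g(y)+\ip{b(y)}{y'-y}$ for all $y'$, and the coordinates of $b(y)$ sum to zero.

\begin{definition}
The pair $(c,y)$ is \emph{$j$-good} if there are points $x_i$ in the base polytopes of $\M_i^{\cP_i}$, called \emph{witnesses}, such that
\[
\|x_1-x_2\|_1\le j\kappa\qquad\text{and}\qquad g(y)-\ip{x_1}{w_1}-\ip{x_2}{w_2}\le4L^2\kappa N .
\]
The left-hand side of the second inequality is called the \emph{gap}.
\end{definition}

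The witnesses are used only in the analysis. This section proves that the weights can be doubled at the price of increasing $j$ by one.

\begin{proposition}\label{prop:scale}
Let $1\le j\le J$, let $(c^\circ,y^\circ)$ be $(j-1)$-good, and let $c=2c^\circ+z$ with $z\in\{0,1\}^V$. A procedure \textup{\texttt{Scale}} finds $y$ such that $(c,y)$ is $j$-good. In expectation it makes at most $38L$ runs and $\tO(n\rho/k)$ queries. Moreover:
\begin{itemize}
\item $\|y-2y^\circ\|_\infty$ is at most $D$ times the number of runs;
\item the new witnesses are averages of the greedy bases at points within $\ell_\infty$-distance $D$ of $y$.
\end{itemize}
\end{proposition}

\subsection{Moving the Weights}

Raising $w_i(e)$ only shrinks the set of predecessors of $e$. Hence there is a \emph{threshold} $\theta_i(e)\in\Z\cup\{\pm\infty\}$, depending only on the other coordinates of $w_i$, such that $e\in B_i$ if and only if $w_i(e)\ge\theta_i(e)$. We call $m_i(e)=\theta_i(e)-w_i(e)$ the \emph{margin}. Thus $e\notin B_i$ if and only if $m_i(e)\ge1$. Infinite thresholds belong to the loops and coloops of $\M_i^{\cP_i}$ and never change.

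\begin{lemma}\label{lem:threshold}
The following hold for $i=1,2$.
\begin{enumerate}
\item[(a)] If each coordinate of $w_i$ changes by at most $s$, then so does each threshold $\theta_i(e)$.
\item[(b)] For $e\notin B_i$, the value $\theta_i(e)$ is determined by $B_i$ and the weights on $B_i$, and it can be computed with $O(\log n)$ queries. If weights outside $B_i$ change but stay below their thresholds, then $B_i$ is unchanged.
\item[(c)] Given a basis $B$ and a set $T$ with $B_i\subseteq B\cup T$, we can compute $B_i$ with $O(|T|\log n)$ queries.
\end{enumerate}
\end{lemma}

\begin{proof}
A threshold is nondecreasing in the other weights, and adding a constant to all weights adds the same constant to it. This gives (a). For (b), Lemma~\ref{lem:binary} finds the last element $f$ of $B_i$ in the fundamental circuit of $e$, unless $e$ is a loop. The basis $B_i$ remains greedy exactly as long as each such $e$ comes after its $f$. For (c), insert the elements of $T\setminus B$ one at a time, each time deleting the last element of the resulting circuit. A deleted element is spanned by its predecessors, so it is not in $B_i$. Hence the final basis is $B_i$.
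\end{proof}

An element is \emph{idle} if it is in neither basis. By Lemma~\ref{lem:threshold}(b), an idle element $e$ stays idle while $y(e)$ ranges over the integers with $c(e)-\theta_2(e)<y(e)<\theta_1(e)$. We call this its \emph{idle interval}. Moving all idle elements within their intervals changes neither the bases, nor the intervals, nor $g$.

Each element has a direction $\sigma(e)\in\{-1,1\}$. In a \emph{bounce}, every idle element $e$ repeats the following $Q$ times: if $y(e)+\sigma(e)$ is in its idle interval, it moves there, and otherwise it reverses $\sigma(e)$. Bounces prevent idle elements from staying close to a threshold for long without reaching it. One run is given in Algorithm~\ref{alg:run}.

\begin{algorithm}[ht]
$p_0\gets0$, and $\sigma(e)\gets1$ for all $e\in V$\\
\For{$t=0$ \textup{to} $N-1$}{
 $b_t\gets b(y_t)$ and $p_{t+1}\gets p_t-b_t$\\
 Apply a bounce to $(y_t,\sigma)$, and let $y_t'$ be the new position\\
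 Draw $\xi_t\in\{0,1\}^V$ uniformly at random\\
 $y_{t+1}\gets y_t'+L\sign(p_{t+1})+\xi_t$\\
 \lIf{$\|p_{t+1}\|_1>j\kappa N$}{\Return (failure, $y_{t+1}$)}
}
\Return (success, a point among $y_0,\dots,y_{N-1}$ minimizing $g$)
\caption{\texttt{Run}$(c,y_0,j)$}\label{alg:run}
\end{algorithm}

The procedure \texttt{Scale} starts a run at $2y^\circ$. After each failure it starts a new run at the returned point. It outputs the point returned by the first successful run. Note that $\|y_{t+1}-y_t'\|_\infty\le s$ and $\|y_{t+1}-y_t\|_\infty\le Q+s$.

\subsection{Few Elements Have Small Margins}

In this subsection we fix $y_0$ and ignore the stopping rule, so that all $N$ steps are executed. Let $X_{i,t}(\tau)$ be the number of elements with $1\le m_i(e)\le\tau$ at $y_t$, and put $X_t(\tau)=X_{1,t}(\tau)+X_{2,t}(\tau)$.

\begin{lemma}\label{lem:entropy}
There are numbers $I_1,\dots,I_N\ge0$ with $\sum_tI_t\le28n\ln n$ such that, for $i=1,2$, $1\le t\le N$, and every integer $\tau\ge1$,
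\[
\E[X_{i,t}(\tau)]\le2\tau\sqrt{\rho I_t}+\tau^2I_t .
\]
In particular, $\sum_{t=1}^N\sqrt{\rho I_t}\le2\Lambda$ and $\sum_{t=1}^N\E[X_t(\tau)]\le16\tau^2\Lambda$.
\end{lemma}

\begin{proof}
Let $\nu_t$ be the distribution of the state $(y,p,\sigma)$ after $t$ steps. We first check that a step without the noise $\xi_t$ is a bijection on states. The maps $(y,p)\mapsto(y,p-b(y))$ and $(y,p)\mapsto(y+L\sign(p),p)$ are invertible. For the bounce, group the positions $y$ by the pair $(B_1,B_2)$ and by the values of $y$ on $B_1\cup B_2$. Each group is a product of idle intervals. The bounce preserves the group and permutes the pairs $(y(e),\sigma(e))$ of each idle element. So it is also a bijection.

It follows that the distribution just before the noise of the $t$th step has entropy $H(\nu_{t-1})$. Let $T_e$ be the map that adds one to $y(e)$. We add the noise one coordinate at a time. Coordinate $e$ replaces the current distribution $\nu$ by $(\nu+T_e\nu)/2$. By \eqref{eq:js}, this raises the entropy by at least $h(\nu,T_e\nu)^2/4$. Adding noise commutes with $T_e$ and does not increase $h$, so $h(\nu,T_e\nu)\ge h(\nu_t,T_e\nu_t)=:h_{t,e}$. Therefore
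\[
I_t:=\sum_{e\in V}h_{t,e}^2\le4\bigl(H(\nu_t)-H(\nu_{t-1})\bigr).
\]
The support of $\nu_N$ has at most $(2(2D+1)(2N+1))^n\le n^{7n}$ states. Summing over $t$ gives $\sum_tI_t\le28n\ln n$.

Fix $i$ and $t$, and let $q_e=\Pr[e\in B_i]$, so that $\sum_eq_e=\rho$. The event $m_i(e)\le\tau$ says that $e\in B_i$ after $y(e)$ is shifted by $\tau$ (for $i=1$) or by $-\tau$ (for $i=2$). The shifted distribution is within distance $\tau h_{t,e}$ of $\nu_t$. The triangle inequality, applied to the square roots of the two distributions restricted to the event $e\in B_i$, gives
\[
\sqrt{\Pr[m_i(e)\le\tau]}\le\sqrt{q_e}+\tau h_{t,e}.
\]
Hence $\Pr[1\le m_i(e)\le\tau]\le2\tau\sqrt{q_e}\,h_{t,e}+\tau^2h_{t,e}^2$. Summing over $e$ and using the Cauchy-Schwarz inequality proves the main claim. The last two claims follow from the Cauchy-Schwarz inequality over $t$ and from \eqref{eq:param}.
\end{proof}

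\begin{lemma}\label{lem:cost}
A run can be executed with $\tO(n\rho/k)$ queries in expectation.
\end{lemma}

\begin{proof}
We compute the initial bases greedily. Put $A=Q+2s$. By Lemma~\ref{lem:threshold}, a positive margin changes by at most $A$ in one step.

To \emph{examine} a pair $(i,e)$ with $e\notin B_i$ is to compute $m_i(e)$. We examine each such pair at time $0$ and whenever $e$ has just left $B_i$. If an examination at time $t$ returns $m$, we schedule the next one for time $t+\lceil m/(2A)\rceil$, and skip it if $e\in B_i$ then. Before that time the margin stays in $[m/2,3m/2]$.

If an examination is not scheduled for the very next step, then $m>2A$. So at every time, each margin in $[1,A]$ is known exactly. This is enough to carry out the bounce. Only elements with such a margin can enter a basis in the current step, so Lemma~\ref{lem:threshold}(c) gives the new bases. Altogether we use $O(\log n)$ queries per examination.

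Define
\[
\Psi=\sum_{t=0}^{N-1}\ \sum_{(i,e):\,e\notin B_i}\frac1{m_i(e)},
\]
where bases and margins are taken at $y_t$ and $1/\infty=0$. Every examination, except possibly the last one of each pair, starts a waiting period that contributes at least $\frac m{2A}\cdot\frac2{3m}=\frac1{3A}$ to $\Psi$. The periods of one pair are disjoint. So there are at most $2n+3A\Psi$ examinations, and by \eqref{eq:param} it suffices to show that $\E[\Psi]=\tO(\Lambda)$.

First consider the terms in which $e$ belongs to the other basis. For each $i$ and $t$ there are at most $\rho$ of them. For $t\ge1$, the expected number with margin at most $\tau$ is at most
\[
\min\bigl\{\rho,\ 2\tau\sqrt{\rho I_t}+\tau^2I_t\bigr\}\le3\tau\sqrt{\rho I_t}.
\]
Grouping the margins up to $N$ by powers of two, we find that they contribute $O(\log N)\sum_t\sqrt{\rho I_t}=O(\Lambda\log N)$ in expectation. Time $0$ and the margins above $N$ contribute $O(\rho)$.

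Next consider idle elements. Call a time \emph{near} for $e$ if $e$ is idle and has a margin at most $A$. Call it \emph{far} if $e$ is idle and both margins exceed $A$. The number of near times, summed over all elements, is at most $n+\sum_{t\ge1}X_t(A)$, and each contributes at most $2$ to $\Psi$.

During a maximal interval of far times, $\sigma(e)$ is constant and every bounce moves $y(e)$ by $Q\sigma(e)$. The rest of a step changes a margin by at most $2s<Q$. So each finite margin of $e$ is a strictly monotone sequence of positive integers, and the interval contributes at most $2(1+\ln N)$. An element that has just left a basis has a margin at most $2s$. Hence every such interval starts at time $0$ or directly after a near time. By Lemma~\ref{lem:entropy}, the idle elements contribute $O((n+A^2\Lambda)\log N)$ in expectation.
\end{proof}

\subsection{Analysis of One Scale}

The quantity $g(y)+L\|p\|_1$ plays the role of energy, and it increases only slowly.

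\begin{lemma}\label{lem:energy}
If a run ends after $t^*$ steps, then $\E\bigl[g(y_{t^*})+L\|p_{t^*}\|_1\bigr]\le g(y_0)+L\kappa N/4$.
\end{lemma}

\begin{proof}
Let $v_t=\sign(p_{t+1})$. Since $g(y_t')=g(y_t)$, the subgradient inequalities at $y_{t+1}$ and at $p_{t+1}$ give
\[
g(y_{t+1})-g(y_t)\le\ip{b_{t+1}}{Lv_t+\xi_t},\qquad
\|p_{t+1}\|_1-\|p_t\|_1\le-\ip{b_t}{v_t}.
\]
Thus the energy increases by at most $\ip{b_t}{\xi_t}+s\|b_{t+1}-b_t\|_1$ in this step.

The first term has conditional mean zero, because the coordinates of $b_t$ sum to zero. By optional stopping, its sum over $t<t^*$ has mean zero. For the second term, as many elements enter $B_i$ as leave it, and those that leave have margin at most $2s$ at $y_{t+1}$. So $\|b_{t+1}-b_t\|_1\le2X_{t+1}(2s)$. By Lemma~\ref{lem:entropy}, the expected total increase is at most $128s^3\Lambda\le2^{10}L^3\Lambda$. This is at most $L\kappa N/4$ by \eqref{eq:param}.
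\end{proof}

A failed run has large momentum, so failures tend to lower $g$. The next lemma limits how fast $g$ can fall. It is important that the bound involves $s$ and not the larger speed $Q$.

\begin{lemma}\label{lem:lower}
Let $x_1,x_2$ be points of the two base polytopes whose gap at $y$ is at most $\gamma$. If $y'$ is reached from $y$ by $t$ steps of one or more runs, then $g(y')\ge g(y)-\gamma-st\|x_1-x_2\|_1$.
\end{lemma}

\begin{proof}
We ignore the loops of $\M_i^{\cP_i}$, on which $x_i$ vanishes. Define $\bar w_i(e)=\max\{w_i(e),\theta_i(e)-1\}$. This equals $w_i(e)$ on $B_i$ and $\theta_i(e)-1$ elsewhere. By Lemma~\ref{lem:threshold}, $B_i$ is also $\bar w_i$-maximum, a bounce leaves $\bar w_i$ unchanged, and the rest of a step changes each coordinate of $\bar w_i$ by at most $s$.

Mark the quantities at $y'$ with primes. Then $\bar w_i'\ge w_i-st$ and $\bar w_1'+\bar w_2'\ge c=w_1+w_2$ coordinatewise. With $x=\min\{x_1,x_2\}$, we obtain
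\begin{align*}
g(y')&\ge\sum_i\ip{x_i}{\bar w_i'}=\ip x{\bar w_1'+\bar w_2'}+\sum_i\ip{x_i-x}{\bar w_i'}\\
&\ge\sum_i\ip{x_i}{w_i}-st\|x_1-x_2\|_1\ \ge\ g(y)-\gamma-st\|x_1-x_2\|_1.\qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:scale}]
For $(c,2y^\circ)$, the old witnesses have gap at most $8L^2\kappa N+\rho\le9L^2\kappa N$. Let $T$ be the number of runs, truncated at an arbitrary positive integer. Let $y^{\rm end}$ be the last position of the $T$th run. At least $T-1$ of these runs fail, so Lemma~\ref{lem:energy} gives
\[
\E[g(y^{\rm end})]-g(2y^\circ)\le\tfrac14L\kappa N\,\E[T]-Lj\kappa N(\E[T]-1).
\]
On the other hand, Lemma~\ref{lem:lower} gives
\[
\E[g(y^{\rm end})]-g(2y^\circ)\ge-9L^2\kappa N-(L+1)(j-1)\kappa N\,\E[T].
\]
Together, $(3L/4-j+1)\,\E[T]\le9L^2+Lj$. As $j\le L/2$, we get $\E[T]\le38L$, and by monotone convergence the same holds without truncation. The query bound now follows from Lemma~\ref{lem:cost}. The bound on $\|y-2y^\circ\|_\infty$ is immediate.

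Consider the successful run, with output $y$. Let $x_i$ be the average of $\one_{B_i}$ over $y_0,\dots,y_{N-1}$. These points are within distance $D$ of $y$. We have $x_1-x_2=-p_N/N$, so $\|x_1-x_2\|_1\le j\kappa$. Since $g(y)\le g(y_t)$ for $t<N$, the gap is
\begin{align*}
g(y)-\frac1N\sum_{t=0}^{N-1}\bigl(g(y_t)+\ip{b_t}{y-y_t}\bigr)
&\le\frac1N\sum_{t=0}^{N-1}\ip{p_t-p_{t+1}}{y_t-y}\\
&=\frac1N\Bigl(\sum_{t=1}^{N-1}\ip{p_t}{y_t-y_{t-1}}-\ip{p_N}{y_{N-1}-y}\Bigr).
\end{align*}
Every $p_t$ has $\ell_1$-norm at most $j\kappa N$, so this is at most $2(Q+s)j\kappa N$. Since $Q+s\le4L$ and $j\le L/2$, the gap is at most $4L^2\kappa N$.
\end{proof}

\section{Rounding Algorithm}\label{sec:round}

We keep the parameters of Section~\ref{sec:relax}. After a call of \texttt{Scale} with index $j$, we may apply the following operation \texttt{Refine}. For $i=1,2$, sort each block of $\cP_i$ by decreasing $w_i$, and cut it wherever two consecutive weights differ by more than $2D$.

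\begin{lemma}\label{lem:refine}
After \textup{\texttt{Refine}}, the values of $w_i$ on a block of $\cP_i$ differ by at most $2Dn$, and the pair $(0,0)$ is $j$-good for the new partitions.
\end{lemma}

\begin{proof}
The first claim is clear. At any point within distance $D$ of $y$, the order defining $B_i$ lists the new blocks in turn. So the witnesses of Proposition~\ref{prop:scale} lie in the new base polytopes. Their gap for zero weights is zero.
\end{proof}

\subsection{Reduction to a Forest}

The \emph{block graph} is the bipartite multigraph whose vertices are the blocks of $\cP_1$ and the blocks of $\cP_2$. Each element of $V$ is an edge joining the two blocks that contain it.

\begin{lemma}\label{lem:forest}
If the block graph is a forest, then a largest common independent set of $\M_1^{\cP_1}$ and $\M_2^{\cP_2}$ can be found with $O(n)$ queries.
\end{lemma}

\begin{proof}
Root each tree and scan the edges in order of nonincreasing depth. Add an edge to $S$ whenever $S$ stays independent in both matroids. Each test concerns one block of each matroid and takes two queries.

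Let $S^*$ be a largest common independent set that agrees with $S$ on the longest possible prefix of the scan. Suppose that they first disagree at $e$. Then $e\in S\setminus S^*$. All other edges at the lower endpoint of $e$ were scanned before $e$, so $S^*+e$ is independent in the matroid of that block. In the other matroid, $S^*+e$ contains a unique circuit. This circuit is not contained in $S$, so it has an edge $f$ scanned after $e$. Then $S^*+e-f$ contradicts the choice of $S^*$.
\end{proof}

\begin{proposition}\label{prop:round}
Suppose that $(0,0)$ is $11\lambda$-good for $\cP_1,\cP_2$. With $\tO(n\rho/k)$ expected queries, we can find a common independent set of $\M_1^{\cP_1}$ and $\M_2^{\cP_2}$ that has size at least $\rho-k$ with probability at least $1-1/n$.
\end{proposition}

\begin{proof}
We perform $\lambda$ rounds. A round starts from $(c,y)=(0,0)$, calls \texttt{Scale} $11\lambda$ times with independent uniformly random vectors $z$, and applies \texttt{Refine}. The index $j$ increases by one with each call and ends at $J$. By Proposition~\ref{prop:scale} and Lemma~\ref{lem:refine}, all calls are valid and their expected cost is $\tO(n\rho/k)$.

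If the final block graph is a forest, we apply Lemma~\ref{lem:forest}. The final witnesses are within distance $J\kappa=k$, so the resulting set has size at least $\rho-k$ by Lemma~\ref{lem:edmonds}. It is also independent for the initial partitions. If the graph is not a forest, we return the empty set.

It remains to bound the probability of the second case. Initially there is no cycle of length one. Let $l$ be a power of two, and suppose that at the start of a round there is no cycle of length at most $l$. We show that, with probability at least $1-80/n^2$, there is no cycle of length at most $2l$ after the round. This suffices, since $2^\lambda\ge n$ and $80\lambda/n^2\le1/n$.

The old graph has at most $16n^4$ cycles of length at most $2l$. For $l=1$, such cycles are pairs of edges. For $l\ge2$, such a cycle consists of four paths of length at most $l/2$. Each of these paths is determined by its endpoints, and there are at most $2n$ vertices.

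At the end of the round, $c$ is uniform on $\{0,\dots,2^{11\lambda}-1\}^V$ and independent of the old graph. For a fixed cycle with edges $e_1,e_2,\dots$ in order, the event
\begin{equation}\label{eq:alt}
\Bigl|\sum_a(-1)^ac(e_a)\Bigr|\le2Dn^2
\end{equation}
has probability at most $(4Dn^2+1)/n^{11}\le5/n^6$. So with probability at least $1-80/n^2$, no old cycle of length at most $2l$ satisfies \eqref{eq:alt}.

Suppose that the new graph has a cycle of length at most $2l$. Its edges form a closed trail in the old graph. This trail is a single cycle, because it is too short to contain two edge-disjoint cycles. Write $c=w_1+w_2$. In the alternating sum of $w_i$, pair up the consecutive edges that meet in a new block of $\cP_i$. By Lemma~\ref{lem:refine}, each pair contributes at most $2Dn$ in absolute value. There are at most $n$ pairs for the two values of $i$ together. So this cycle satisfies \eqref{eq:alt}, which proves the claim.
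\end{proof}

\subsection{Whole Algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:near}]
Start with the partitions that have a single block, and put $c^\circ=w_1+w_2$ and $y^\circ=w_1$. Taking an optimal common basis as both witnesses shows that $(c^\circ,y^\circ)$ is $0$-good, since $7\rho\le4L^2\kappa N$.

Call \texttt{Scale} $11\lambda$ times with $z=0$. This gives an $11\lambda$-good pair $(Kc^\circ,y)$. The expected number of runs is polylogarithmic. If the number exceeds $n$, we start again from $(c^\circ,y^\circ)$, which at most doubles the expected cost. We thus have $\|y-Ky^\circ\|_\infty\le KnD\le Kn^4$. The excess of the pair $y,\,Kc^\circ-y$ is therefore at most $7\rho K+2\rho Kn^4=O(n^{16})$.

Apply \texttt{Refine}. Obtain $\tilde w_1$ from $y$ and $\tilde w_2$ from $Kc^\circ-y$ by raising each weight to the maximum in its block of $\cP_1$ or $\cP_2$, respectively. Each weight changes by at most $2Dn\le2n^4$, which gives the first guarantee of the theorem. The $\tilde w_i$-maximum bases of $\M_i$ are now exactly the bases of $\M_i^{\cP_i}$.

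By Lemma~\ref{lem:refine}, Proposition~\ref{prop:round} applies to these partitions. Let $S$ be its output. Extend $S$ to a basis $B_i$ of $\M_i^{\cP_i}$ with $O(n)$ queries. Then $|B_1\setminus B_2|\le\rho-|S|$, which is at most $k$ with probability at least $1-1/n$.
\end{proof}

\section{Faster Shortest Augmenting Paths}\label{sec:paths}

Let $G$ be a digraph on $V$ with positive integer arc lengths $\ell$, and let each vertex carry a label $\phi(v)\in\Z\cup\{\infty\}$. For $Z\subseteq V$, the operation \texttt{Relax}$(Z)$ is one round of the Bellman-Ford algorithm in $G[Z]$. That is, it simultaneously replaces each $\phi(v)$, $v\in Z$, by the minimum of $\phi(v)$ and the values $\phi(u)+\ell(u,v)$ over the arcs $(u,v)$ with $u\in Z$.

\begin{proposition}\label{prop:sssp}
Suppose that \textup{\texttt{Relax}}$(Z)$ costs $O(|Z|\log n)$ queries, both in $G$ and in its reverse. Let $X\subseteq V$, and let $\Delta\le n^{O(1)}$ be a power of two. With $\tO(n)$ expected queries, we can find all vertices at distance less than $\Delta$ from $X$, together with their distances.
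\end{proposition}

We prove this in Sections~\ref{subsec:use} and~\ref{subsec:build}, and apply it to matroids in Section~\ref{subsec:augment}.

\subsection{Distances from a Hierarchy}\label{subsec:use}

Put $d=\lceil\log_{10/9}n\rceil+\log_2\Delta+1$ and $q=\lceil40d(1+\ln n)\rceil$. Both are polylogarithmic.

\begin{definition}
Let $R_0\in\{\frac12,1,2,4,\dots,\Delta\}$. An \emph{$R_0$-hierarchy} is a rooted tree whose nodes are labeled by pairs $(U,R)$, with root $(V,R_0)$. A node is a leaf if $|U|\le1$ or $R=\frac12$. Otherwise it has an ordered list of at most three children, whose sets are possibly overlapping subsets of $U$, such that:
\begin{enumerate}
\item[(H1)] the vertex sequence of every walk of length at most $R$ in $G[U]$ can be divided into consecutive, possibly empty, segments that lie in the sets of the children, in order;
\item[(H2)] each child is either a pair $(U',R)$ with $|U'|\le0.9|U|$, or a \emph{cluster} $(U',R/2)$ with $\dist_G(u,v)\le4qR$ for all $u,v\in U'$.
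\end{enumerate}
\end{definition}

A hierarchy has depth at most $d$. For $Z\subseteq V$, let $\load(Z)$ be the sum of $|U\cap Z|$ over all nodes $(U,R)$. Let $G^+$ be obtained from $G$ by adding, for each cluster $(U',R')$, a \emph{shortcut} of length $8qR'$ between every ordered pair of distinct vertices of $U'$. By (H2), $G^+$ and $G$ have the same distances. Their induced subgraphs may have different distances.

In this subsection \texttt{Relax} acts on $G^+$. The shortcuts are known, so they cost no queries. For $Z\subseteq V$, we define the \emph{sweep} of a node $(U,R)$ recursively. It calls \texttt{Relax}$(U\cap Z)$, and then, for each child in order, sweeps the child and calls \texttt{Relax}$(U\cap Z)$ again. Let \texttt{Sweep}$(Z)$ be the sweep of the root. It uses $O(\load(Z)\log n)$ queries.

\begin{lemma}\label{lem:sweep}
Let $P$ be a path from $u$ to $v$ in $G^+[Z]$ with $\ell(P)\le R_0$. If $\phi(u)\le\alpha$ before \textup{\texttt{Sweep}}$(Z)$, then $\phi(v)\le\alpha+8q\,\ell(P)$ afterwards.
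\end{lemma}

\begin{proof}
For every shortcut, fix a path of $G$ with the same ends and no greater length. Substituting these paths turns each path of $G^+$ into a walk of $G$, which we call its expansion. The expansion may leave $Z$.

We prove the following by induction from the leaves. The sweep of a node $(U,R)$ has the stated effect on every path $P$ of $G^+[Z]$ whose expansion lies in $U$, provided that $\ell(P)\le R$ or the node is a cluster.

If the node is a cluster and $\ell(P)>R$, then the first \texttt{Relax} uses the shortcut from $u$ to $v$, of length $8qR<8q\,\ell(P)$. So assume $\ell(P)\le R$. At a leaf, $P$ has no arcs. At any other node, (H1) divides the expansion into segments. This divides $P$ into possibly empty subpaths whose expansions lie in the children, in order. Each subpath has length at most $R$, so the induction hypothesis applies to it. Two consecutive nonempty subpaths are joined by one arc of $P$, and this arc is relaxed between the two recursive sweeps.
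\end{proof}

\begin{lemma}\label{lem:exact}
Suppose we are given an $R_0$-hierarchy, sets $X\subseteq U\subseteq V$, and a power of two $\Delta'$ with $1\le\Delta'\le8qR_0$. With $\tO(\load(U))$ queries, we can compute all distances less than $\Delta'$ from $X$ in $G^+[U]$. The same holds for distances to $X$.
\end{lemma}

\begin{proof}
Write $\dist(v)$ for the distance from $X$ in $G^+[U]$. Set $\phi=0$ on $X$ and $\phi=\infty$ elsewhere, and call \texttt{Solve}$(U,0,\Delta')$ of Algorithm~\ref{alg:solve}.

\begin{algorithm}[ht]
\lIf{$\delta=1$}{\Return}
\For{$a'=a$ \textup{and then} $a'=a+\delta/2$}{
 \texttt{Relax}$(Z)$, and then \texttt{Sweep}$(Z)$\\
 $Z'\gets Z$\\
 \lIf{$\delta/2\le R_0$}{$Z'\gets\{v\in Z\mid a'\le\phi(v)<a'+4q\delta\}$}
 \texttt{Solve}$(Z',a',\delta/2)$
}
\caption{\texttt{Solve}$(Z,a,\delta)$}\label{alg:solve}
\end{algorithm}

Labels change only along arcs of $G^+[U]$, so $\phi\ge\dist$ always holds. Call $v$ \emph{correct} if $\phi(v)=\dist(v)$, and fix a shortest path forest rooted at $X$. We show that a call makes every vertex with distance in $[a,a+\delta)$ correct, provided that
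\begin{enumerate}
\item[(i)] all these vertices belong to $Z$, and
\item[(ii)] each of them that is a root, or whose parent has distance less than $a$, is already correct.
\end{enumerate}
Both conditions hold for the initial call. For $\delta=1$ the claim follows from (ii), since lengths are positive integers.

Let $\delta>1$. Condition (ii) is inherited by the first recursive call. For the second call, the additional parents have distance in $[a,a+\delta/2)$. They lie in $Z$ and are correct after the first call, so \texttt{Relax}$(Z)$ establishes (ii).

For (i), we need only consider the case $\delta/2\le R_0$. Let $\dist(v)\in[a',a'+\delta/2)$, and let $u$ be the first vertex with distance at least $a'$ on the forest path to $v$. Then $u$ is correct, and the path from $u$ to $v$ lies in $Z$ and has length less than $\delta/2$. Lemma~\ref{lem:sweep} gives
\[
a'\le\phi(v)\le\dist(u)+8q\bigl(\dist(v)-\dist(u)\bigr)<a'+4q\delta .
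\]
So $v\in Z'$. This proves the claim. At the end, the labels below $\Delta'$ are exactly the distances below $\Delta'$.

To count queries, consider the calls with a given third argument $\delta'$. Their second arguments are increasing multiples of $\delta'$. If $\delta'>R_0$, there are at most $8q$ such calls. Otherwise, a vertex passed to the call at $a'$ has $\phi(v)<a'+8q\delta'$ from then on, so it is excluded from all calls at $a'+8q\delta'$ or later. In both cases each vertex takes part in at most $8q$ of the calls. The total cost is $O(q\log(2\Delta')\load(U)\log n)$.

Reversing the order of the children at every node gives a hierarchy for the reverse graph. This proves the statement about distances to $X$.
\end{proof}

\subsection{Building a Hierarchy}\label{subsec:build}

\begin{lemma}\label{lem:split}
Suppose we are given an $R_0$-hierarchy and a pair $(U,R)$, where $|U|\ge2$ and $R$ is a power of two with $1\le R\le2R_0$. With $\tO(\load(U))$ expected queries, we can construct children of $(U,R)$ satisfying (H1) and (H2), so that each $v\in U$ lies in at most $1+1/d$ children in expectation.
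\end{lemma}

\begin{proof}
For $X\subseteq U$, let $\Bout_a(X)$ be the set of vertices at distance at most $aR$ from $X$ in $G^+[U]$, where $G^+$ comes from the given hierarchy. Define $\Bin_a(X)$ likewise with distances to $X$. For $a\le2q$, Lemma~\ref{lem:exact} computes such a ball with $\tO(\load(U))$ queries. We describe one attempt, which computes $O(\log n)$ balls.

Sample $O(\log n)$ uniformly random vertices $z\in U$ and compute $\Bin_q(z)$ and $\Bout_q(z)$. Since $z\in\Bout_q(x)$ if and only if $x\in\Bin_q(z)$, this gives estimates of $|\Bout_q(x)|/|U|$ and $|\Bin_q(x)|/|U|$ for every $x\in U$. By Hoeffding's inequality, all estimates are accurate to within $1/8$ with probability at least $3/4$. Call $x$ \emph{out-light} if its first estimate is below $3/8$, and \emph{in-light} if its second estimate is below $3/8$.

\emph{Case 1: some vertex $x$ is neither out-light nor in-light.} Choose $a$ uniformly from $\{q,\dots,2q-1\}$ and take the three sets
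\[
U\setminus\Bout_a(x),\qquad\Bout_{a+1}(x)\cap\Bin_{a+1}(x),\qquad\Bout_{a+1}(x)\setminus\Bin_a(x).
\]
The middle set is a cluster, since any two of its vertices are joined through $x$ with length at most $4qR$.

Consider a walk of length at most $R$ in $G[U]$. It lies in the first set until it visits $\Bout_a(x)$, and from then on it stays in $\Bout_{a+1}(x)$. This remainder lies in $\Bin_{a+1}(x)$ up to its last visit to $\Bin_a(x)$, and in the third set afterwards. So (H1) holds.

If the estimates are accurate, the first and third sets have size at most $3|U|/4$. A vertex gets at most one extra copy for each of the rings $\Bout_{a+1}(x)\setminus\Bout_a(x)$ and $\Bin_{a+1}(x)\setminus\Bin_a(x)$ that contains it. Its expected number of extra copies is thus at most $2/q$.

\emph{Case 2: otherwise.} By symmetry, assume that at least half of the vertices are out-light. Order the out-light vertices uniformly at random, and independently choose $a$ uniformly from $\{0,\dots,q-1\}$. By binary search, find the shortest prefix $X$ with $|\Bout_a(X)|\ge|U|/4$. Take the two sets
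\[
U\setminus\Bout_a(X),\qquad\Bout_{a+1}(X).
\]
Property (H1) holds as before.

A vertex $v$ lies in both sets only if its distance from some prefix is in $(aR,(a+1)R]$. The $t$th vertex of the order is strictly closer to $v$ than all earlier ones with probability at most $1/t$. So the distances from the prefixes to $v$ take at most $1+\ln n$ finite values in expectation. Hence $v$ lies in both sets with probability at most $(1+\ln n)/q\le1/(40d)$.

By Markov's inequality, the overlap has size at most $|U|/10$ with probability at least $3/4$. The first set has size at most $3|U|/4$. If the estimates are accurate, the last vertex of $X$ adds at most $|U|/2$ vertices to the ball, so $|\Bout_a(X)|\le3|U|/4$. When the overlap is also small, the second set has size at most $0.85|U|$.

We accept an attempt if all its sets other than the cluster have size at most $0.9|U|$, and otherwise we try again. An attempt is accepted with probability at least $1/2$. In both cases a vertex has at most $1/(40d)$ extra copies in expectation, and conditioning on acceptance at most doubles this value.
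\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:sssp}]
A single node is a $\frac12$-hierarchy. Given an $R_0$-hierarchy with $R_0<\Delta$, we build a $2R_0$-hierarchy from the root down by Lemma~\ref{lem:split}.

Conditioned on the old hierarchy, the expected number of new nodes of any given depth that contain $v$ is at most $(1+1/d)^d\le3$. So $v$ lies in $O(d)$ new nodes in expectation. The function $\load$ of the old hierarchy is additive over vertices, so the construction costs $\tO(\load(V))$ expected queries. The new hierarchy has expected load $O(dn)$, whatever the old one was.

Thus each of the $\log_2\Delta+1$ constructions costs $\tO(n)$ queries in expectation. Finally, apply Lemma~\ref{lem:exact} to the $\Delta$-hierarchy with $U=V$ and $\Delta'=\Delta$.
\end{proof}

\subsection{Update with a Shortest Path}\label{subsec:augment}

The update below is the classical primal-dual augmentation~\cite{Fra,Mur}. Only its query complexity is new.

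\begin{proof}[Proof of Theorem~\ref{thm:augment}]
Define the exchange graph $G$ on $V$ as follows. Let $u\in B_i$ and $v\notin B_i$ be such that $B_i-u+v$ is a basis of $\M_i$. For $i=1$ add the arc $(u,v)$, and for $i=2$ add the arc $(v,u)$. The \emph{cost} of this arc is $w_i(u)-w_i(v)\ge0$, and its length is $n$ times its cost plus one. The elements of $B_1\setminus B_2$ are \emph{sources}, and those of $B_2\setminus B_1$ are \emph{sinks}.

We first implement \texttt{Relax}$(Z)$. For the arcs of $\M_1$, sort $Z\cap B_1$ by increasing $\phi(u)+nw_1(u)$. One application of Lemma~\ref{lem:binary} for each $v\in Z\setminus B_1$ finds the best arc entering $v$. For the arcs of $\M_2$, process $Z\setminus B_2$ by increasing $\phi(v)-nw_2(v)$. For each $v$, use Lemma~\ref{lem:binary} repeatedly to find and mark all its unmarked out-neighbors in $Z\cap B_2$. Each $u$ is then marked through its best entering arc. This takes $O(|Z|\log n)$ queries in total, and the reverse graph is symmetric.

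Let $\delta(v)$ be the minimum cost of a path from a source to $v$, and let $\delta^*$ be the minimum of $\delta$ over the sinks. For an integer $\tau$ with $0\le\tau\le\delta^*$, put $\pi=\min\{\delta,\tau\}$ and consider the pair $w_1+\pi,\ w_2-\pi$. The cost of an arc changes by $\pi(\text{tail})-\pi(\text{head})$ and stays nonnegative. So both bases remain maximum, and the excess decreases by $\tau|B_1\setminus B_2|$. As the excess is nonnegative, $\delta^*\le n^{17}$.

Apply Proposition~\ref{prop:sssp} to the sources, with $\Delta$ the least power of two that is at least $n(n^{17}+1)$. A path has fewer than $n$ arcs, so $\delta(v)=\lfloor\dist(v)/n\rfloor$. This gives $\delta^*$ and the vector $\pi$ for $\tau=\delta^*$, and we update the weights with it. One more call of \texttt{Relax}$(V)$ in $G$ finds a best entering arc for every vertex, and hence a shortest path $P$ from the sources to the sinks. It has cost $\delta^*$ and, subject to this, the fewest arcs.

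Under the new weights, the arcs of $P$ have cost zero. No arc of cost zero skips forward along $P$, since it would give a path of the same cost with fewer arcs. The arcs of cost zero describe the exchanges in the matroid of maximum bases of $\M_i$. In that matroid, the exchanges on $P$ therefore form the unique perfect matching between the elements they remove and the elements they add. By \cite[Theorem 39.12 and Theorem 39.13]{Sch}, exchanging along a unique perfect matching gives a basis. So performing all exchanges on $P$ gives maximum bases of both matroids.

The vector $\one_{B_1}-\one_{B_2}$ changes only at the two ends of $P$, where it becomes zero. Hence $|B_1\setminus B_2|$ decreases by one.
\end{proof}

\section{Approximate Matroid Intersection}\label{sec:approx}

\begin{proof}[Proof of Theorem~\ref{thm:approx}]
Greedily find a maximal common independent set, and let $r_0\ge r/2$ be its size. If $\varepsilon r_0<1$, then $r<2/\varepsilon$ and Theorem~\ref{thm:main} suffices. Otherwise put $k=\varepsilon r_0$.

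For an integer $\rho\in[r_0,2r_0]$, we use the following test. It fails at once if one of the matroids has rank less than $\rho$. Otherwise, truncate both matroids to rank $\rho$, and execute the algorithm of Proposition~\ref{prop:round} $O(\log n)$ times with single-block partitions. Abort an execution when it exceeds four times the query bound of that proposition. The test passes if some execution returns a common independent set of size at least $\rho-k$. It uses $\tO(n/\varepsilon)$ queries.

If $\rho\le r$, the truncations have a common basis, so the hypothesis of Proposition~\ref{prop:round} holds. Each execution then succeeds with probability at least $1/2$, and the test passes with probability at least $1-1/n^2$.

Treat $r_0$ as passing and $2r_0+1$ as failing. Binary search finds a passing value $\rho$ such that $\rho+1$ fails. With probability at least $1-1/n$, no tested value that is at most $r$ fails. In that case $\rho\ge r$, and we have a common independent set of size at least $r-k\ge(1-\varepsilon)r$.
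\end{proof}

\end{document}
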